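# Multiplicative subgroups of fixed index in finite fields are not sumsets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rudnev and Tyrrell classified the additive decompositions of multiplicative subgroups of prime fields. We prove the generalized Sárközy conjecture over all finite fields: for fixed $r\ge2$ and every sufficiently large prime power $q\equiv1\pmod r$, the subgroup of index $r$ in $\mathbb F_q^*$ is not a nontrivial sumset. In fixed characteristic we also describe the sumsets *contained* in this subgroup whose summands have size at least $q^{1/2-\delta}$. This gives a power saving over the square-root bound for cliques in Paley graphs of fixed characteristic and nonsquare order.

## 1. Introduction

Let $q=p^n$, let $r\ge2$ divide $q-1$, and let $H\le\mathbb F_q^*$ be the subgroup of index $r$. Its order is $d=(q-1)/r$. A decomposition $H=A+B$ is *nontrivial* if $|A|,|B|\ge2$.

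### Previous results

Sárközy [Sa] conjectured that the quadratic residues modulo a large prime have no nontrivial decomposition. For prime $q$, Hanson and Petridis [HP] showed that any decomposition has $|A||B|=d$. Kalmynin [Ka] showed that a nontrivial one has $|A|=|B|$, and proved Sárközy's conjecture. Rudnev and Tyrrell [RT] completed the prime case: a nontrivial decomposition exists only if $d=4$. Cochrane, Yip and Yoo [CYY] gave a shorter proof and a stability refinement, again for prime fields.

Over general finite fields some restriction is necessary, because multiplicative groups of subfields can be sumsets. The *generalized Sárközy conjecture* asserts that there is no nontrivial decomposition when $r$ is fixed and $q$ is large. It is stated in [Y1] and recorded as open in [Co, Conjecture 1.1]. Three kinds of partial results were known:

- Shparlinski [Sh] determined the order of magnitude of the summands.
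- Yip [Y1] excluded decompositions $A+B+C$, and excluded $A+A$ under conditions on the base-$p$ digits of $d$.
- Cochrane [Co] excluded two-element summands and treated certain families of small subgroups.

### New results

We prove the conjecture.

**Theorem 1.** *For every $r\ge2$ there is $q_0(r)$ with the following property. If $q\ge q_0(r)$ is a prime power with $q\equiv1\pmod r$, then the subgroup of index $r$ in $\mathbb F_q^*$ has no nontrivial additive decomposition.*

The threshold does not depend on the characteristic or on the extension degree. Unlike the prime-field theorem of [RT], Theorem 1 does not address an index that grows with $q$.

In fixed characteristic we prove considerably more. If $q=T^2$, a *line* means an affine $\mathbb F_T$-line in $\mathbb F_q$. A *circle* means a set $\{z:(z-c)^{T+1}=\gamma\}$ with $c\in\mathbb F_q$ and $\gamma\in\mathbb F_T^*$.

**Theorem 2.** *Fix $r\ge2$ and a prime $p\nmid r$. Let $k$ be the order of $p$ modulo $r$, write $(p^k-1)/r=\sum_{i<k}d_ip^i$ in base $p$, and put*
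$$\theta=\frac1k\sum_{i<k}\log_p(p-d_i)<1,\qquad \delta=\frac{1-\theta}{30}.$$
*There is $C=C(p,r)$ such that the following holds for all large $q=p^n\equiv1\pmod r$. If $A+B\subseteq H$ and $|A|,|B|\ge Cq^{1/2-\delta}$, then:*

*(a) $q$ is a square and $r\mid\sqrt q+1$;*

*(b) some line or circle contains all but $O(q^{2/15})$ points of $(-A)\cup B$;*

*(c) $|A+B|\le q/r^2+O(q^{2/3})$.*

The exceptional case does occur: (a) implies $\mathbb F_{\sqrt q}^*\subseteq H$, so one can take $-A$ and $B$ to be disjoint subsets of $\mathbb F_{\sqrt q}$.

When $-1\in H$, the generalized Paley graph joins $x,y\in\mathbb F_q$ if $x-y\in H$. Splitting a clique into two halves $-A$ and $B$ gives the following.

**Corollary 3.** *Unless (a) holds, the generalized Paley graph has clique number $O_{p,r}(q^{1/2-\delta})$. For example, the Paley graph of order $q=5^n$, with $n$ odd, has clique number $O(q^{0.49})$.*

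To my knowledge, the previous bounds for Paley graphs of nonsquare order were constant multiples of $\sqrt q$; see [HP, Y2].

### Method

In extension fields the Hanson–Petridis polynomial can vanish identically [Y1]. We choose polynomials of this type that are forced to vanish, and dualize that fact. The result is a two-variable polynomial with many highly ramified fibres. This places many of the points $(b,b^T)$, $b\in B$, on a curve of small degree, where $T$ is a power of $p$. Weil's bound then identifies the curve. Forced vanishing in Stepanov's method is also used, for a different problem, in [St].

This argument handles $n\ge3$. For $n\le2$ we reduce to an exact Hanson–Petridis factorization, and then use and extend the differential method of [CYY].

## 2. Conventions and tools

Put $K=\overline{\mathbb F}_p$, $\alpha=|A|$ and $\beta=|B|$. Implied constants may depend on $r$. In Section 5 they may also depend on $p$. Besides Lucas' theorem on binomial coefficients, we use four known facts.

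**(S)** If $H=A+B$ is nontrivial and $q$ is large, then $\alpha,\beta\asymp\sqrt q$. This is due to Shparlinski [Sh]; see [Y1, Lemma 2.3].

**(W)** An absolutely irreducible affine curve of degree $\Delta$ over $\mathbb F_T$ has $T+O(\Delta^2\sqrt T)$ rational points. This follows from Weil's bound for singular curves [AP], since the arithmetic genus is $O(\Delta^2)$.

**(V)** Let $\chi$ be a nontrivial multiplicative character of $\mathbb F_T$, and let $|u_x|,|v_y|\le1$. Vinogradov's bound states that
$$\Big|\sum_{x\in X,\,y\in Y}u_xv_y\chi(x-y)\Big|\le\sqrt{T|X||Y|}.$$

**(B)** By Bézout's theorem, coprime polynomials $G_1,G_2\in K[x,y]$ of bidegrees $(e_1,n_1)$ and $(e_2,n_2)$ have at most $e_1n_2+e_2n_1$ common zeros, counted with multiplicity. If $(y-y_0)^m$ divides both $G_i(x_0,y)$, the multiplicity at $(x_0,y_0)$ is at least $m$.

## 3. Frobenius curves

A *Frobenius curve of degree at most $\Delta$* is a pair $(\Gamma,T)$ such that:

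- $T$ is a power of $p$ with $1<T<q$;
- $\Gamma\in K[x,y]$ is irreducible and has degree at most $\Delta$ in each variable;
- both partial derivatives $\Gamma_x,\Gamma_y$ are nonzero.

Its point set is $Z=\{z\in\mathbb F_q:\Gamma(z,z^T)=0\}$.

**Proposition 4.** *Fix $C_0\ge1$, and let $q$ be large in terms of $r$ and $C_0$. Suppose that $A+B\subseteq H$, and that a Frobenius curve of degree at most $\Delta\le C_0q^{1/15}$ satisfies*
$$|A|,\ |B\cap Z|\ge q^{13/30}/C_0.$$
*Then (a), (b) and (c) hold, with constants depending only on $r$ and $C_0$.*

*Proof.* **Step 1: $q=T^2$.** This step uses only the inequality $|Z|^3>8\Delta^4q$. Exchanging $x$ and $y$ and replacing $T$ by $q/T$ preserves $|Z|$. So we may assume that $U=T^2/q\ge1$.

The polynomial $\Gamma(y^{q/T},y)$ is nonzero. Otherwise $\Gamma$ would be proportional to $x-y^{q/T}$, and $\Gamma_y$ would vanish. Hence $|Z|\le2\Delta q/T$, which gives
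$$2\Delta^2U\le 8\Delta^4q/|Z|^2<|Z|.$$

Let $\sigma$ raise coefficients to the $T$-th power, and put $G(x,y)=\Gamma^\sigma(y,x^U)$. Raising $\Gamma(z,z^T)=0$ to the $T$-th power gives $G(z,z^T)=0$ for $z\in Z$. By (B), $\Gamma\mid G$.

Suppose $U>1$. Then $G_x=0$ while $\Gamma_x\ne0$, so $\Gamma^2\mid G$. Therefore $\Gamma$ divides $G_y=(\Gamma_x)^\sigma(y,x^U)$. The coprime polynomials $\Gamma^\sigma$ and $(\Gamma_x)^\sigma$ then have infinitely many common zeros, which is impossible.

Thus $q=T^2$, and the curve $\Gamma=0$ is stable under $(x,y)\mapsto(y^T,x^T)$. Write $\bar z=z^T$ and choose $\omega\in\mathbb F_q\setminus\mathbb F_T$. Use coordinates $\xi_1,\xi_2$ given by $x=\xi_1+\omega\xi_2$ and $y=\xi_1+\bar\omega\xi_2$. In these coordinates the curve is defined over $\mathbb F_T$, and its rational points are the $(z,\bar z)$ with $z\in Z$.

**Step 2: the curve is a line or a circle.** For all but $O(\Delta^2)$ elements $a\in A$, the polynomials $\Gamma(-a,y)$ and $\Gamma(x,-\bar a)$ have full degree and no repeated roots. Discard the other elements.

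For each remaining $a$, let $D_a$ and $D'_a$ be the zero sets of $x+a$ and $y+\bar a$ on the smooth projective model of the curve. These sets are nonempty and have at most $\Delta$ elements. They consist of simple zeros at smooth affine points. Let $A'$ be the set of $a$ with $D_a\ne D_a'$, and put $s=|A'|$.

Take $a_1,\dots,a_l\in A'$, with $0\le l\le2$, such that the sets $D_{a_i}\cup D'_{a_i}$ are disjoint. Suppose that $\prod_i(x+a_i)^{u_i}(y+\bar a_i)^{v_i}$ is an $r$-th power in the function field. A point lying in exactly one of $D_{a_i},D'_{a_i}$ shows that $r$ divides one of $u_i,v_i$. A point of the other set then shows that $r$ divides both. By Kummer theory, the curve
$$\Gamma(x,y)=0,\qquad X_i^r=x+a_i,\qquad Y_i^r=y+\bar a_i\qquad(i\le l)$$
is absolutely irreducible.

This curve has degree $O(\Delta)$. It is defined over $\mathbb F_T$ after the same change of coordinates in each pair $(X_i,Y_i)$. Its rational points correspond to tuples $z\in Z$, $X_i\in\mathbb F_q$ with $X_i^r=z+a_i$. So (W) gives
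$$\#\{z\in Z:z+a_1,\dots,z+a_l\in H\}=T/r^l+O(\Delta^2\sqrt T).$$
In particular $|Z|=O(T)$. The disjointness condition fails for only $O(s\Delta)$ pairs in $A'$. Hence
$$(1-1/r)^2s^2|B\cap Z|\le\sum_{z\in Z}\Big(\sum_{a\in A'}\big(1_H(z+a)-1/r\big)\Big)^2\ll s\Delta T+s^2\Delta^2\sqrt T.$$
Since $\Delta^2\sqrt T=o(|B\cap Z|)$, we obtain $s\ll q^{2/15}$.

Thus $D_a=D'_a$, and consequently $-a\in Z$, for all but $O(q^{2/15})$ elements of $A$. For two such elements $a\ne a'$, the functions $(y+\bar a)/(x+a)$ and $(y+\bar a')/(x+a')$ have the same divisor. They are therefore proportional, so $\Gamma$ has bidegree $(1,1)$. By the symmetry found in Step 1, $Z$ is a line or a circle.

Now repeat the argument with $A$ and $B$ exchanged, using the curve $\Gamma(-x,-y)$. It shows that all but $O(q^{2/15})$ elements of $B$ lie in $Z$. This proves (b).

**Step 3: (a) and (c).** Put $A_1=A\cap(-Z)$ and $B_1=B\cap Z$. Apart from at most one point, $Z$ is the image of $\mathbb F_T$ under a Möbius map $\phi$ defined over $\mathbb F_q$. The difference $\phi(x)-\phi(y)$ is the product of $x-y$, a function of $x$, and a function of $y$.

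Let $\chi$ be a character with kernel $H$. If $\chi$ were nontrivial on $\mathbb F_T^*$, then (V) applied to $\sum\chi(a+b)$ would give $(|A_1|-1)(|B_1|-1)\le T$. This is false. So $T-1\mid d$, which proves (a).

If $Z$ is a line, then $|A_1+B_1|\le T$. If $Z$ is a circle, write $b=c+\zeta$ and $-a=c+\zeta'$, where $\zeta\bar\zeta=\zeta'\bar\zeta'=\gamma$. Then
$$(a+b)^{T-1}=-\gamma/(\zeta\zeta'),$$
and this must be a root of unity of order dividing $(T+1)/r$. Hence $|A_1|,|B_1|\le(T+1)/r$. In either case the exceptional points contribute $O(q^{1/2+2/15})$ sums. This proves (c). ∎

## 4. Auxiliary polynomials

Let $Q>1$ be a power of $p$, and write $d+e=Qh$ with $0<e<Q$. Let $L\subset K[t]$ be the span of the monomials $t^i$ with $p\nmid\binom ei$. Every polynomial $(t+b)^e$ lies in $L$.

**Lemma 5.** *Suppose that $A+B\subseteq H$, and that integers $1\le j\le J$ satisfy*
$$j(\beta-1)\ge h,\qquad p\nmid\binom{h+j-1}{J}.$$
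*Put $I=J-j+1$. For each $b\in B$ there is $\Phi_b\in L\otimes K[y]$, of $y$-degree at most $J$, such that*
$$\Phi_b(a,a^Q)=0\quad(a\in A),\qquad \Phi_b\equiv(t+b)^e\pmod{(y+b^Q)^I}.\tag{1}$$

*Proof.* Let $\mathcal V\subseteq K^A$ consist of the functions $a\mapsto g(a,a^Q)$ with $g\in L\otimes K[y]$ and $\deg_yg<j$. Take any $(c_a)\in\mathcal V^\perp$, and put
$$N=h+j-1,\qquad F(X)=\sum_{a\in A}c_a(X+a^Q)^N.$$
Since $(a+b)^d=1$, the $i$-th Taylor coefficient of $F$ at $b^Q$ is
$$\binom Ni\sum_ac_a(a+b)^e(a^Q+b^Q)^{j-1-i}.$$
This vanishes for $i<j$. As $j\beta>N$, it follows that $F=0$.

Taking $i=J$ shows that the function $a\mapsto(a+b)^e(a^Q+b^Q)^{-I}$ is orthogonal to $(c_a)$. So this function lies in $\mathcal V$. Let $g_b$ represent it, and take $\Phi_b=(t+b)^e-(y+b^Q)^Ig_b$. ∎

The next lemma is a discriminant argument in the spirit of Dyson's lemma. The Frobenius curve arises from inseparability.

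**Lemma 6.** *Let $M,I\ge1$ and $1\le e_0<Q$, and assume $\beta\ge16Me_0$. Let $0\ne\Lambda\in K[x,y]$ satisfy $\deg_x\Lambda\le e_0$ and $\deg_y\Lambda\le MI<q/Q$. Suppose there are integers $0\le m_b\le I$ with*
$$(y+b^Q)^{m_b}\mid\Lambda(b,y)\quad(b\in B),\qquad\sum_bm_b\ge I\beta/2.$$
*Then there is a Frobenius curve with $|B\cap Z|\ge\beta/(8M)$ and $\deg_y\Gamma\le8M$. Moreover, $\deg_x\Gamma$ is at most the $x$-degree of some irreducible factor of $\Lambda$.*

*Proof.* Discard the at most $e_0$ elements $b$ for which $\Lambda(b,y)$ is the zero polynomial. The remaining $m_b$ have sum at least $I\beta/4$.

List the irreducible factors of $\Lambda$ that involve $y$, with repetition, as $G_i(x,y^{U_i})$. Here $U_i$ is a power of $p$, and $G_i(x,Y)$ is irreducible with $\partial_YG_i\ne0$. Put $\nu_i=\deg_YG_i$, and let $o_i(b)$ be the order of vanishing of $G_i(b,Y)$ at $Y=-b^{QU_i}$. Then
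$$\sum_iU_i\nu_i\le MI,\qquad m_b\le\sum_iU_io_i(b).$$
So some $i$ satisfies $\sum_bo_i(b)\ge\nu_i\beta/(4M)$.

Applying (B) to $G_i$ and $\partial_YG_i$ gives $\sum_b\max(o_i(b)-1,0)\le2e_0\nu_i$. Therefore $o_i(b)>0$ for at least $\nu_i\beta/(8M)$ elements $b$. In particular $\nu_i\le8M$. The number of these elements exceeds $\nu_i$, so $G_i$ involves $x$.

Write $G_i(x,Y)=G(x^{U},Y)$, where $U\le e_0$ is a power of $p$ and $G_x\ne0$. Obtain $\Gamma$ from $G(x,-y)$ by taking $U$-th roots of the coefficients, and put $T=QU_i/U$. Then $1<T<q$, and $\Gamma(b,b^T)=0$ whenever $o_i(b)>0$. ∎

## 5. Fixed characteristic: proof of Theorem 2

Note that $q$ is a power of $p^k$. Choose powers $Q$ and $W$ of $p^k$ with
$$Q\asymp q^{1/15},\qquad QW\asymp q^{1/2+\delta}.$$
The residues of $d$ modulo $Q$ and $QW$ are $(Q-1)/r$ and $(QW-1)/r$. Hence $e=Q-(Q-1)/r$, and the digits of $e-1$ are the numbers $p-1-d_i$, repeated periodically. By Lucas' theorem,
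$$\rho:=\dim L\le2Q^\theta,\qquad\text{so}\qquad\rho W\ll q^{1/2-\delta}.$$

Take $J=W-1$ and $j=(1-1/r)(W-1)$. Then $I\ge W/r$. The number
$$Q(h+j)=d+QW-(QW-1)/r$$
is divisible by $QW$. So $h+j-1\equiv-1\pmod W$, and $p\nmid\binom{h+j-1}J$. For $C$ large enough we also have $j(\beta-1)\ge h$ and $\alpha>\rho J$.

Apply Lemma 5. Form the $\beta\times\rho$ matrix over $K[y]$ whose rows are the $t$-coefficients of the $\Phi_b$. At $y=a^Q$ it annihilates the nonzero vector $(a^i)_{t^i\in L}$. Every $\rho\times\rho$ minor therefore has at least $\alpha$ roots and degree at most $\rho J$, so it is zero.

By Cramer's rule there is a nonzero linear functional $\ell$ that kills every $\Phi_b$ and whose values $\ell(t^i)\in K[y]$ have degree at most $\rho J$. Put
$$\Lambda(x,y)=\ell\big((t+x)^e\big)=\sum_{t^i\in L}\binom eix^{e-i}\ell(t^i).$$
This polynomial is nonzero. By (1), $(y+b^Q)^I$ divides $\Lambda(b,y)$ for every $b\in B$.

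Lemma 6 applies with $e_0=e$, $M=r\rho$ and $m_b=I$. It gives a Frobenius curve of degree $O(Q)$ with
$$|B\cap Z|\gg\beta/\rho\gg q^{1/2}Q^{-(1+\theta)/2}\gg q^{13/30}.$$
Proposition 4 completes the proof. ∎

## 6. Large characteristic, $n\ge3$

In Sections 6 and 7 we assume that $H=A+B$ is nontrivial and that $p$ is large in terms of $r$, and we derive a contradiction. The notation $o(1)$ refers to $p\to\infty$, uniformly in $n$. By (S), $\alpha,\beta\asymp\sqrt q$.

If $U>1$ divides $q$, then $rd\equiv-1\pmod U$, and so
$$(d\bmod U)\ge(U-1)/r.\tag{2}$$
We now take $Q=p$. Thus $e\le(1-1/r)p+1$, and $L$ consists of all polynomials of degree at most $e$.

When $n$ is even, put $T=\sqrt q$ and $\bar z=z^T$. Choose $1\le u<r$ with $u\equiv-T\pmod r$, and set
$$f=\frac{T+u}r,\qquad E=\frac{uT+1}r.$$
Then $0<E<T$ and $d+E=Tf$, so
$$z^E=\bar z^f\qquad(z\in H).\tag{3}$$
Since $u^2\equiv1\pmod r$, there are two possibilities:

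- $u=1$, in which case $E=f$, $p\nmid f$ and $d=f(T-1)$;
- $u^2>r$, in which case $E>f$.

For the rest of this section $n\ge3$, so $p=o(\sqrt q)$. Put $\varepsilon=1/(100r)$.

**Proposition 7.** *Let $d/\beta\le X\le2\sqrt q$. Assume one of the following:*

*(i) $n$ is odd;*

*(ii) $n$ is even and $X\le E-2p$;*

*(iii) $n$ is even, $u=1$ and $T\le X\le T+E-2p$.*

*Then $\alpha+\beta\le(1+2\varepsilon)X$ or $\alpha\le(e/p+4\varepsilon)X$.*

*Proof.* **Parameters.** Put $j=\lceil X/p\rceil+1$ and $m=e+p(j-1)$. Then $j(\beta-1)\ge h$ and $X\le m<X+2p$. Let $U=p^{\lfloor(n-1)/2\rfloor}$, so that $p\le U=o(\sqrt q)$. Let $pJ$ be the least multiple of $U$ exceeding $(1+\varepsilon)X$. Then
$$pJ=(1+\varepsilon+o(1))X,\qquad pI=(\varepsilon+o(1))X.$$

We claim that $\binom{h+j-1}J\equiv\binom{d+m}{pJ}$ is nonzero modulo $p$. Put $d'=d\bmod pU$. By (2), $pJ\le d'+m$.

In cases (i) and (ii) we have $d'+m<pU$. The only nonzero digit of $pJ$ is then at most the corresponding digit of $d+m$.

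In case (iii) we have $d+m=fT+(d'+m-T)$ and $0\le pJ-T\le d'+m-T<T$. The same comparison applies to the digit in position $U$. The digit of $pJ$ in position $T$ is $1$, and that of $d+m$ is nonzero because $p\nmid f$.

Lucas' theorem proves the claim. So Lemma 5 supplies polynomials $\Phi_b$, each of $t$-degree $e$.

**The case of a common factor.** Suppose that all the $\Phi_b$ have a common factor $G$ of positive $t$-degree. Since $\Phi_b(t,-b^p)=(t+b)^e$ has full degree, $G(t,-b^p)$ is a nonconstant divisor of $(t+b)^e$. So $G(-b,-b^p)=0$ for every $b\in B$.

For any $b_0\in B$, the polynomial $\Phi_{b_0}(t,t^p)$ is nonzero because $e<p$. It vanishes on the disjoint sets $A$ and $-B$. Hence
$$\alpha+\beta\le e+pJ\le(1+2\varepsilon)X.$$

**The coprime case.** Now suppose that the $\Phi_b$ have no common factor in $K(y)[t]$. Let $S_i$ be the $K(y)$-span of the polynomials $t^v\Phi_b$ with $v\le i$ and $b\in B$. Let $c_i$ be its codimension in the space of polynomials of $t$-degree at most $e+i$.

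We use a classical fact. If a nonzero finite-dimensional space $S$ of polynomials satisfies $\dim(S+tS)=\dim S+1$, then $S$ has a basis $g,tg,\dots,t^{\dim S-1}g$. To see this when $\dim S\geq2$, put $S'=\{s\in S:ts\in S\}$. Then $\dim S'=\dim S-1$ and $S'+tS'=S$, so induction applies.

By coprimality, $S_i$ can have such a basis only if $c_i=0$. Therefore the sequence $c_i$ decreases strictly until it reaches zero, and then stays zero.

Put $w=\lfloor\varepsilon p\rfloor$. Suppose first that $c_{2w}=0$. Then the coefficient matrix of the $t^v\Phi_b$, $v\le2w$, has a nonzero minor of size $e+2w+1$. This minor vanishes at every $y=a^p$, so
$$\alpha\le(e+2w+1)J\le(e/p+4\varepsilon)X.$$

It remains to rule out $c_{2w}>0$. In that case $c_w>w$. Put $\kappa=\dim S_w<p$ and $n_0=\lfloor pJ/w\rfloor=O(I)$. We seek a nonzero functional $\ell$ that kills $S_w$ and whose values $\ell(t^i)\in K[y]$, $i\le e+w$, have degree at most $n_0$. This is a linear system over $K$ with $(\kappa+c_w)(n_0+1)$ unknowns and at most $\kappa(n_0+J+1)$ equations. There are more unknowns than equations, so $\ell$ exists.

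Since $e+w<p$, the polynomial $\Lambda(x,y)=\ell((t+x)^{e+w})$ is nonzero. Applying $\ell$ to $(t+b)^{w-v}\Phi_b$ and using (1), we obtain
$$(y+b^p)^I\mid(\partial_x^v\Lambda)(b,y)\qquad(b\in B,\ 0\le v\le w).$$

Let $\Lambda_0$ be the greatest common divisor of $\Lambda,\partial_x\Lambda,\dots,\partial_x^w\Lambda$. All $x$-degrees are less than $p$. So an irreducible factor of $\Lambda_0$ that involves $x$ divides $\Lambda$ to multiplicity greater than $w$. Its $x$-degree is therefore at most $p/w=O(1)$.

Let $m_b\le I$ be maximal such that $(y+b^p)^{m_b}$ divides $\Lambda_0(b,y)$. A generic $K$-linear combination of the polynomials $(\partial_x^v\Lambda)/\Lambda_0$ is coprime to $\Lambda/\Lambda_0$. Applying (B) to this pair gives
$$\sum_b(I-m_b)\le2pn_0=o(I\beta).$$
Thus Lemma 6 applies to $\Lambda_0$ with $e_0=p-1$ and $M=O(1)$. It gives a Frobenius curve of degree $O(1)$ with $|B\cap Z|\gg\sqrt q$. By Proposition 4, $|A+B|<d$, a contradiction. ∎

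### The contradiction for $n\ge3$

Assume $\alpha\le\beta$. If $n$ is odd, or if $d/\beta\le E-2p$, apply Proposition 7 with $X=d/\beta\le\alpha$. Both alternatives are impossible.

So $n$ is even and $E-2p<d/\beta\le\sqrt d$. This rules out $u^2>r$. Hence $u=1$ and $\alpha>f-2p$. Three cases remain.

**Case $\alpha<f$.** Here $X=d/\alpha$ satisfies $T\le X\le T+O(p)$. Apply Proposition 7(iii) with $A$ and $B$ exchanged. Both alternatives fail, because $\beta\ge X$ and $\alpha\sim X/r$.

**Case $\alpha\ge f$ and $r\le3$.** Here $p\equiv-1\pmod r$, so $e/p=1/r+o(1)$. Apply Proposition 7(iii) with $A$ and $B$ exchanged and $X=T$. Both alternatives fail, because $\alpha+\beta\ge2\sqrt d>1.1T$ and $\beta\ge\sqrt d\sim T/\sqrt r$.

**Case $\alpha\ge f$ and $r\ge4$.** Here $\beta^2\ge d=f(rf-2)>(2f-1)^2$, so $\beta\ge2f$.

Choose $A'\subseteq A$ with $|A'|=f$. Let $\ell_a(t)$ be the Lagrange basis polynomials for the nodes $\bar a$, $a\in A'$. Put
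$$G(x,t)=t^f+\sum_{a\in A'}\ell_a(t)\big((x+a)^f-\bar a^f\big).$$
Then $G(x,\bar a)=(x+a)^f$ for $a\in A'$. By (3), $G(b,t)=(t+\bar b)^f$ for $b\in B$. Since $\sum\ell_a=1$, the polynomial $G-x^f$ has $x$-degree less than $f$.

Write the coefficient of $t^{f-1}$ in $G$ as $fg(x)$. Then $\deg g<f$ and $g(b)=\bar b$ for $b\in B$. So $g$ is nonconstant and does not depend on $A'$.

The polynomial $fG-(t+g)G_t$ has $x$-degree at most $2f-2$ and vanishes at every $x=b\in B$. It is therefore zero. It follows that $g(x)+\bar a$ divides $(x+a)^f$ for every $a\in A$.

If $cx^\kappa$ is the leading term of $g$, we conclude that $g(x)+\bar a=c(x+a)^\kappa$. Setting $x=b$ shows that $z^T=cz^\kappa$ for every $z\in H$. This is impossible, since $\kappa<T<d$.

## 7. Large characteristic, $n\le2$

Assume $\alpha\le\beta$. As $p$ is large, we have $\alpha\ge5$ and $e\le p-5$. For a finite set $S$, put $c_S(s)=\prod_{s'\ne s}(s-s')^{-1}$. Lagrange interpolation gives
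$$\sum_{s\in S}c_S(s)(x+s)^i=\begin{cases}0,&0\le i<|S|-1,\\1,&i=|S|-1.\end{cases}\tag{4}$$

**Lemma 8.** *We have $\alpha\le e$. Moreover, $\beta\le e$ or $\beta\ge2\alpha$.*

*Proof.* If $n=1$, then $e=p-d>\beta$. So assume that $n=2$ and $\beta>e$. Now $T=p$ and $E=e$.

First let $u>1$, so that $r\ge3$ and $f<e$. If $\alpha>f$, choose $S\subseteq A$ of size $f+1$. Conjugating (4) and using (3), we get
$$\sum_{a\in S}\overline{c_S(a)}(x+a)^e=1$$
for all $x\in B$, and hence identically. Comparing coefficients gives $\sum_a\overline{c_S(a)}a^i=0$ for $0\le i\le f$. This contradicts the invertibility of the Vandermonde matrix. So $\alpha\le f<e$, and $\beta\ge d/f\ge2f\ge2\alpha$.

Now let $u=1$, so that $e=f$. If $\alpha<f$, then $\beta>d/f=p-1\ge2\alpha$, as required. Suppose instead that $\alpha\ge f$. We use a conjugation argument in the spirit of Blokhuis [Bl].

Let $S\subseteq B$ have size $f+1$. By (3) and (4), the polynomial
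$$\sum_{b\in S}\big(c_S(b)-\overline{c_S(b)}\big)(x+b)^f$$
has degree less than $f$ and vanishes on $A$. It is therefore zero. By Vandermonde again, every $c_S(b)$ lies in $\mathbb F_p$.

Since $\beta\ge\sqrt d\ge f+2$, we may compare sets $S$ that differ in one element. This gives $(b-b_1)/(b-b_2)\in\mathbb F_p$ for all distinct $b,b_1,b_2\in B$. So $B$ lies on a line.

The group $H$ is a union of $f$ punctured lines through $0$. A line avoiding $0$ thus meets $H$ in at most $f<\beta$ points. So every translate $a+B$ lies on the line through $0$ parallel to $B$. This gives $d\le p$, which is false. ∎

### 7.1. Local relations

The factorization below is that of [HP]. Relations (6) and (7) are Kalmynin's [Ka], in the form used in [CYY]. Put
$$P(x)=\prod_{a\in A}(x+a),\qquad R(x)=\prod_{b\in B}(x-b),\qquad N=d+\alpha-1,$$
and let $F(x)=\sum_ac_A(a)(x+a)^N-1$.

Since $\alpha\le e$, Lucas' theorem gives $p\nmid\binom N{\alpha-1}$. By (4), $F$ has degree $d$ and vanishes to order at least $\alpha$ at each $b\in B$. As $\alpha\beta\ge d$, we conclude that
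$$\alpha\beta=d,\qquad F=\binom N{\alpha-1}R^\alpha.$$

The Taylor coefficient of $F$ of order $\alpha+i$ at $b$ is $\binom N{\alpha+i}\sum_ac_A(a)(a+b)^{-1-i}$. Also $\sum_ac_A(a)/(x+a)=(-1)^{\alpha-1}/P(x)$. Taking $i=0$ shows that
$$P(b)R'(b)^\alpha\ \text{ is independent of }b\in B.\tag{5}$$
Put $D=d-1$, which is nonzero modulo $p$ because $rD\equiv-(r+1)$. Put $s=P'/P$ and $w=P''/P$. Dividing the cases $i=1,2$ by the case $i=0$ gives, at each $b\in B$,
$$\frac{D}{\alpha+1}s=\frac{\alpha R''}{2R'},\tag{6}$$
$$\frac{D(D-1)}{(\alpha+1)(\alpha+2)}\Big(s^2-\frac w2\Big)=\frac{\alpha R'''}{6R'}+\binom\alpha2\Big(\frac{R''}{2R'}\Big)^2.\tag{7}$$

By (6), there is a polynomial $V$ of degree at most $\alpha-2$ with
$$\alpha(\alpha+1)PR''-2DP'R'+VR=0.\tag{8}$$
Comparing leading terms, the coefficient of $x^{\alpha-2}$ in $V$ is $\beta(\beta+1)\alpha(\alpha-1)$.

Differentiate (8), evaluate at $b$, and use the result together with (6) to eliminate $R$ from (7). We obtain
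$$\lambda s^2-\mu w+V/P=0\qquad\text{on }B,\tag{9}$$
where
$$\lambda=\frac{D(\alpha-1)\big((3\alpha+2)D+2\alpha(\alpha+1)\big)}{\alpha(\alpha+1)(\alpha+2)},\qquad\mu=\frac{3D(D-1)}{\alpha+2}+2D.$$

### 7.2. The case $\beta\ge2\alpha$

Here the factorization with $A$ and $B$ exchanged may be unavailable, so we use only (9). The polynomial $\lambda P'^2-\mu PP''+VP$ has degree at most $2\alpha-2$ and vanishes on $B$. So it is zero.

Evaluating at a root of $P$ gives $\lambda=0$. Then $V=\mu P''$, so $\mu=\beta(\beta+1)$ in $\mathbb F_p$.

On the other hand, $\lambda=0$ forces $3\alpha+2\ne0$ and $D=-2\alpha(\alpha+1)/(3\alpha+2)$. Since $\beta=(D+1)/\alpha$, this gives
$$\mu=-\frac{2\alpha(\alpha+1)}{(3\alpha+2)^2},\qquad\beta(\beta+1)=\frac{(\alpha+1)(\alpha+2)(2+\alpha-2\alpha^2)}{\alpha^2(3\alpha+2)^2}.$$
Hence
$$\mu-\beta(\beta+1)=\frac{(\alpha+1)(\alpha-2)}{\alpha^2(3\alpha+2)}\ne0,$$
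a contradiction.

### 7.3. The case $\beta\le e$

We adapt the argument of [CYY, Section 3]. Over $\mathbb F_{p^2}$ an additional case, $\alpha+\beta+2=p$, arises.

The relations above now also hold with $A$ and $B$ exchanged. After the substitution $x\mapsto-x$, this exchanges $(P,\alpha)$ and $(R,\beta)$. The counterpart of (6) shows that $V=\beta(\beta+1)P''$ at the roots of $P$, and hence identically. Thus
$$\alpha(\alpha+1)PR''-2DP'R'+\beta(\beta+1)P''R=0.\tag{10}$$

Translate $A$ and $B$ in opposite directions so that $\sum a=0$. Let $k\ge1$ be least such that $\sum a^k$ or $\sum b^k$ is nonzero. By Newton's identities, $k\le\alpha$. Each element of $H$ is uniquely a sum $a+b$, so
$$0=\sum_{a,b}(a+b)^k=\beta\sum a^k+\alpha\sum b^k.$$
Both power sums are therefore nonzero, and $k\ge2$. Newton's identities now give
$$P=x^\alpha+\xi x^{\alpha-k}+\cdots,\qquad R=x^\beta+\eta x^{\beta-k}+\cdots,\qquad\alpha\eta=-(-1)^k\beta\xi\ne0.$$
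The coefficient of $x^{\alpha+\beta-2-k}$ in (10) is
$$k\beta\xi\big[(\beta+1)(k+1)-2(\alpha+1)\big]+k\alpha\eta\big[(\alpha+1)(k+1)-2(\beta+1)\big].$$
So $p$ divides $(\beta-\alpha)(k+3)$ if $k$ is even, and $p$ divides $(\alpha+\beta+2)(k-1)$ if $k$ is odd. Since $2\le k\le\alpha\le\beta\le p-5$, either $\alpha+\beta+2=p$ or $\alpha=\beta$.

**Suppose $\alpha+\beta+2=p$.** By symmetry we may drop the ordering of $\alpha,\beta$ and assume that $\beta$ is odd. Dividing (10) by $\alpha+1$ gives
$$(\alpha PR'-\beta P'R)'=0.$$
The polynomial in parentheses has degree less than $p$, so it is constant. Thus $P(b)R'(b)$ is constant on $B$. By (5), so is $P(b)^{\alpha-1}$.

The odd number $\gcd(\alpha-1,d)=\gcd(\alpha-1,\beta)$ divides both $p-3$ and $p^2-1$. It therefore divides $8$, and so equals $1$. Since $P(b)\in H$, it follows that $P$ is constant on $B$. Hence $R'$ is constant on $B$. This is impossible, because $R'$ has degree $\beta-1\ge1$.

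**Suppose $\alpha=\beta$.** Then $r\alpha^2+1=0$ in $\mathbb F_p$. Put $\psi(x)=3x^3-2x^2-6x+2$. At the complex roots of $rx^2+1$, both $\psi(x)$ and $\psi(x)-3x$ have real part $2+2/r$. Their resultants with $rx^2+1$ are therefore nonzero integers depending only on $r$. So for large $p$ we may define
$$c=\frac12+\frac{3\alpha}{2\psi(\alpha)}\in\mathbb F_p,\qquad\text{and}\qquad c\notin\{\tfrac12,1\}.\tag{11}$$

Equation (10) and its derivative become
$$\alpha(PR''+P''R)=2(\alpha-1)P'R',\qquad\alpha(PR'''+P'''R)=(\alpha-2)(P'R''+P''R').\tag{12}$$
We also have
$$\lambda=\frac{(\alpha^2-1)^2(3\alpha-2)}{\alpha(\alpha+2)},\qquad\mu-\alpha(\alpha+1)=\frac{(\alpha+1)\psi(\alpha)}{\alpha+2}.$$
So (6) and (9) give $P''R'=cP'R''$ at the roots of $R$. By symmetry, $P'R''=cP''R'$ at the roots of $P$. Together with (12), this shows that
$$(\alpha-2)(P''R'-cP'R'')=(1-c)\alpha P'''R\tag{13}$$
at all $2\alpha$ roots of $PR$. Both sides have degree less than $2\alpha$, so (13) is an identity.

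At a root of $R$, put $Y=P'^2R''/P$. From (12) and the derivative of (13) we obtain
$$\alpha P'R'''=(\alpha-2)(1+c)Y,\qquad\alpha P''R''=2(\alpha-1)cY,$$
$$\alpha(c\alpha-2)P'''R'=(\alpha-2)c\big((3\alpha-4)c-\alpha\big)Y.$$
Consequently
$$(\alpha-1)c(c\alpha-2)(P'R'''+P'''R')=(\alpha-2)\big(2(\alpha-1)c^2-c-1\big)P''R''$$
at the roots of $R$. By symmetry this also holds at the roots of $P$, so it too is an identity. Comparing leading coefficients gives
$$2c(c\alpha-2)=2(\alpha-1)c^2-c-1,$$
that is, $(c-1)(2c-1)=0$. This contradicts (11).

## 8. Proof of Theorem 1

Sections 6 and 7 give a number $p_0(r)$ such that $H$ has no nontrivial decomposition when $p\ge p_0(r)$, whatever the value of $n$.

There are finitely many primes $p<p_0(r)$. For each of them, and for $q$ large, a nontrivial decomposition would have $\alpha,\beta\asymp\sqrt q$ by (S). Theorem 2(c) would then give
$$(q-1)/r=|A+B|\le q/r^2+O(q^{2/3}),$$
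which fails for large $q$. ∎
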